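\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FL}{\mathcal{F}_L}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Vt}{\widetilde{V}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dbar}{\bar{\partial}}

\begin{document}

\title[Moving subvarieties of modular varieties]{Linear volume bounds for moving subvarieties of orthogonal modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
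We prove that a subvariety of dimension at least two through a very general point of an orthogonal modular variety $X$ has degree at least a constant times the volume of $X$, the constant depending only on $\dim X$. In the moduli space of $K3$ surfaces of large genus $g$, the least geometric genus of a surface through a very general point has exact order $g^{10}$.
\end{abstract}

\section{Introduction}

\subsection{Main result}

Let $\D$ be the Hermitian symmetric domain of type IV of dimension $n\geq3$, let $\Gamma<\Aut(\D)$ be a lattice, and put $X=\Gamma\backslash\D$. The $\mathbb{Q}$-line bundle $\LL$ of modular forms of weight $1$ is ample on the Baily--Borel compactification $X^*$. For an irreducible subvariety $V\subset X$ with closure $V^*$ we write
\[
\deg V=(\LL^{\dim V}\cdot V^*),\qquad \vol(X)=(\LL^n).
\]
The basic examples are the varieties $\FL$ defined by the stable orthogonal groups of even lattices $L$ of signature $(2,n)$.

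Ma \cite{Ma1} proved that all but finitely many $\FL$ with $n\geq15$ are of general type, and later treated the full orthogonal groups \cite{Ma2}. He regarded this as a sign that generic polarized hyperK\"ahler manifolds are hard to construct explicitly. We ask how hard: how small can a subvariety through a very general point be? Complete intersections of modular forms of bounded weight have degree of order $\vol(X)$. Our main result says that in dimension at least two nothing is substantially smaller.

\begin{theorem}\label{main}
For each $n\geq3$ there is a constant $C$ such that, for every lattice $\Gamma<\Aut(\D)$, every subvariety $V$ of dimension $\geq2$ through a very general point of $X$ satisfies
\[
\deg V\geq C^{-1}\vol(X).
\]
\end{theorem}

The group may have torsion and need not be a congruence group. Combining the theorem with \cite{Ma1}, we obtain a birational statement. Let $\vol(K_V)$ be the volume of the canonical bundle of a smooth projective model of $V$.

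\begin{corollary}\label{birational}
Fix $n\geq15$ and $2\leq d\leq n$. For all but finitely many even lattices $L$ of signature $(2,n)$, the minimum of $\vol(K_V)$ over the $d$-dimensional subvarieties through a very general point of $\FL$ lies between $C^{-1}\vol(\FL)$ and $C\vol(\FL)$, where $C$ depends only on $n$.

For the moduli space of polarized $K3$ surfaces of large genus $g$, this minimum has exact order $g^{10}$. So does the least geometric genus of a surface through a very general point.
\end{corollary}

The prototype of such linear bounds is the estimate for the gonality of modular curves \cite{Ab}. In higher dimension, Brunebarbe \cite{Br} showed that the volumes of all subvarieties tend to infinity with the level; see also Hwang--To \cite{HT}. Bounds that apply to every subvariety cannot be linear in $\vol(X)$, because Shimura subvarieties have much smaller degree. Linear bounds are known for waists in small real codimension, by Bader--Sauer \cite{BS} and Fr\k{a}czyk--Lowe \cite{FL}. The theorem of \cite{BS} concerns real codimension two, which corresponds to divisors. Theorem \ref{main} reaches real codimension $2n-4$, although the real rank is $2$. For $K3$ surfaces, Agostini--Barros--Lai \cite{ABL} bounded the degree of irrationality of the moduli space from above, by $O(g^{10})$ for infinitely many $g$.

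Our method does not cover curves (Remark \ref{curves}), so we obtain no lower bound for the covering gonality or the degree of irrationality. The constant $C$ is not made explicit.

\subsection{Domains of higher rank}

From now on $\D$ is any irreducible bounded symmetric domain of dimension $n$ and rank $r\geq2$. Let $p$ be its genus, so that $K_{\D}=p\LL$. Thus $p=n$ for type IV, $p=g+1$ for the Siegel space of degree $g$, and $p=a+b$ for $\mathrm{U}(a,b)$. Theorem \ref{main} is a special case of the following.

\begin{theorem}\label{general}
There is a constant $C$, depending only on $\D$, with the following property. Let $\Gamma<\Aut(\D)$ be a lattice, and let $V$ be a subvariety through a very general point of $X$ with $1\leq\operatorname{codim}V\leq p-2$. Then
\begin{enumerate}
\item $\deg V\geq C^{-1}\vol(X)$;
\item every nonzero modular form of weight $k$ vanishes along $V$ to order at most $Ck$.
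\end{enumerate}
\end{theorem}

The proof also gives a weak Lefschetz theorem. Such theorems are known for ample normal bundles, by Nori \cite{No} and Napier--Ramachandran \cite{NR}. Here nefness is enough.

\begin{theorem}\label{lefschetz}
Let $\Gamma$ be a torsion-free lattice and $V\to X$ a holomorphic immersion of a connected projective manifold, of codimension between $1$ and $p-2$. If the normal bundle is nef, then the image of $\pi_1(V)$ has finite index in $\Gamma$.
\end{theorem}

\subsection{The two growth rates}\label{ssec:plan}

We reduce Theorem \ref{general} to three propositions. The identity component $G$ of $\Aut(\D)$ has index at most $2$, so we may assume $\Gamma<G$. Let $\omega$ be the invariant Chern form of $\LL$, and let $|A|$ be the measure of $A\subset X$ with respect to $\omega^n$. Then $|X|=\vol(X)$ by \cite{Mu}. We write $N_R(A)$ for the open $R$-neighbourhood of $A$ in the \emph{Kobayashi} distance $d$ of $\D$, normalized in \S\ref{ssec:prelim}.

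The weight $k$ always runs over the multiples of a fixed, sufficiently divisible integer. Let $H_k$ be the space of $\Gamma$-invariant holomorphic sections of $\LL^k$ on $\D$ that are square integrable on $X$. For large $k$ this is the space of cusp forms, and
\begin{equation}\label{eq:dim}
\dim H_k=\vol(X)\,k^n/n!+o(k^n).
\end{equation}
Let $\Vt\subset\D$ be the preimage of $V$. For an integer $m\geq1$, let $S_k(m)\subset H_k$ consist of the forms vanishing to order $\geq km$ at every point of $\Vt$. Put
\[
F(m)=\limsup_{k\to\infty}\; n!\,k^{-n}\dim H_k/S_k(m).
\]
We estimate the growth of $F$ in two ways. The first says that it is slow when $V$ moves.

\begin{proposition}\label{slow}
If $V$ has codimension $c\geq1$ and passes through a very general point of $X$, then for all $m\geq1$
\[
F(m)\leq m^cF(1),\qquad F(m)\leq\binom{n}{c}m^c\deg V.
\]
\end{proposition}

The next two propositions say that $F$ grows fast until it is comparable to $\vol(X)$.

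\begin{proposition}\label{localize}
There is a constant $C_0$, depending only on $\D$, such that for every lattice $\Gamma$ and every subvariety $V\subsetneq X$ there is a nonempty open set $A\subset X$ with
\[
F(1)\leq2|A|,\qquad |N_R(A)|\leq F(m)\quad\text{whenever } R\geq1,\ m\geq C_0Re^R.
\]
\end{proposition}

\begin{proposition}\label{expand}
For $0<\varepsilon<1$ there is $R_0$, depending only on $\D$ and $\varepsilon$, with the following property. For every discrete subgroup $\Gamma<G$, every open $A\subset X=\Gamma\backslash\D$ with $0<|A|<\infty$, and every $R\geq R_0$,
\[
|N_R(A)|\geq\min\{e^{(p-1-\varepsilon)R}|A|,\ R^{-2}|X|\}.
\]
\end{proposition}

Theorem \ref{general} follows from these. Take $\varepsilon=1/2$. Fix $R\geq R_0$, depending only on $\D$, so large that $m=\lceil C_0Re^R\rceil$ satisfies $2m^{p-2}<e^{(p-3/2)R}$. Since $c\leq p-2$, Propositions \ref{slow} and \ref{localize} give
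\[
|N_R(A)|\leq F(m)\leq2m^{p-2}|A|<e^{(p-3/2)R}|A|.
\]
Proposition \ref{expand} therefore forces
\begin{equation}\label{eq:key}
F(m)\geq|N_R(A)|\geq R^{-2}\vol(X).
\end{equation}
With the second inequality of Proposition \ref{slow}, this proves (1).

For (2), let $f\neq0$ have weight $k_1$ and order $\tau k_1$ along $V$, with $\tau>m$. After replacing $f$ by a power, we have $f^jH_{k-jk_1}\subset S_k(m)$ for $j=\lceil km/(\tau k_1)\rceil$. By \eqref{eq:dim},
\[
F(m)\leq\bigl(1-(1-m/\tau)^n\bigr)\vol(X)\leq nm\tau^{-1}\vol(X).
\]
Hence $\tau\leq nmR^2$ by \eqref{eq:key}.

The three propositions are proved in \S\ref{sec:slow}, \S\ref{sec:localize} and \S\ref{sec:expand}. Corollary \ref{birational} and Theorem \ref{lefschetz} are proved in \S\ref{sec:appl}.

\begin{remark}\label{curves}
For a curve in a variety of type IV we have $c=p-1$, so the two growth rates coincide. We do not expect that Proposition \ref{expand} can be improved, since $p-1$ is the expected growth rate near a one-dimensional cusp. Whether Theorem \ref{main} holds for curves remains open.
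\end{remark}

\section{Proof of Proposition \ref{slow}}\label{sec:slow}

The argument combines the differentiation method of Ein--K\"uchle--Lazarsfeld \cite{EKL} and Nakamaye \cite{Na} with a Macaulay-type count of monomials.

It suffices to treat a very general member $V$ of an irreducible family that covers $X$. Indeed, the Chow variety of $X^*$ has countably many components. By induction on the dimension of the base, the remaining subvarieties lie in countably many families that do not cover $X$.

Near a general point of $V$, the map $\D\to X$ is a local isomorphism. Restricting the family to a suitable $c$-dimensional slice of its base, we obtain coordinates $(z,w)\in\Delta^{n-c}\times\Delta^c$ in which each $\{w=t\}$ is an open piece of a member $V_t$, with $V_0=V$. We trivialize $\LL^k$ there.

Fix $k$, and let $H^j(t)\subset H_k$ be the space of forms of order $\geq j$ along $V_t$. Since $V$ is very general, $\dim H^j(t)$ is constant near $t=0$, so these spaces form a holomorphic subbundle. For $f\in H^j(0)$, let $\operatorname{in}_j(f)$ be the part of its Taylor expansion of degree $j$ in $w$. Put
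\[
I_j=\operatorname{in}_j(H^j(0))\simeq H^j(0)/H^{j+1}(0),\qquad h_j=\dim I_j.
\]

\begin{lemma}\label{macaulay}
We have $(j+1)h_{j+1}\leq(j+c)h_j$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Extend $f\in H^{j+1}(0)$ to a holomorphic family $f_t\in H^{j+1}(t)$, and write
\[
f_t=\sum_{|\alpha|\geq j+1}f_\alpha(z,t)(w-t)^\alpha.
\]
The form $\partial f_t/\partial t_i|_{t=0}$ lies in $H^j(0)$, and its part of degree $j$ is $-\partial_{w_i}\operatorname{in}_{j+1}(f)$. Hence $\partial_{w_i}I_{j+1}\subset I_j$.

Order the monomials $z^\beta w^\alpha$ first by $\beta$, in the degree-lexicographic order, and then lexicographically by $\alpha$. Let $\Lambda_j$ be the set of exponents $(\beta,\alpha)$ of the smallest monomials of nonzero elements of $I_j$. It has $h_j$ elements. If $(\beta,\alpha)\in\Lambda_{j+1}$ and $\alpha_i>0$, then $(\beta,\alpha-e_i)\in\Lambda_j$ by the first paragraph. Therefore
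\[
(j+1)h_{j+1}=\sum_{(\beta,\alpha)\in\Lambda_{j+1}}\sum_i\alpha_i
\leq\sum_{(\beta,\alpha)\in\Lambda_j}\sum_i(\alpha_i+1)=(j+c)h_j.\qedhere
\]
\end{proof}

The lemma says that $h_j/\binom{j+c-1}{c-1}$ is nonincreasing in $j$. Put $q(N)=\sum_{j<N}h_j$, so that $q(km)=\dim H_k/S_k(m)$. Taking weighted averages, we see that $q(N)/\binom{N+c-1}{c}$ is nonincreasing in $N$. Thus
\[
q(km)\leq m^cq(k),\qquad q(km)\leq\binom{km+c-1}{c}h_0.
\]
Finally
\[
h_0\leq h^0(V^*,\LL^k)=\deg V\cdot k^{n-c}/(n-c)!+o(k^{n-c}).
\]
Letting $k\to\infty$ proves Proposition \ref{slow}.

\section{Localization of the vanishing conditions}\label{sec:localize}

This section proves Proposition \ref{localize}. The guiding picture is Berman's description of partial Bergman kernels by equilibrium envelopes \cite{Be}. We need a version that is uniform in $\Gamma$ and $V$, and we prove it directly. All constants in this section depend only on $\D$.

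\subsection{Preliminaries}\label{ssec:prelim}

We use the Harish-Chandra realization, in which $\D\subset\mathbb{C}^n$ is the unit ball of a norm $\|\cdot\|$; see \cite{Sa}. Let $o$ be the origin and $K<G$ its stabilizer. The Kobayashi distance is the invariant length metric with
\[
d(o,z)=\log\frac{1+\|z\|}{1-\|z\|}.
\]
Its open balls are denoted $B(x,R)$. With $dd^c=\frac{i}{2\pi}\partial\dbar$, we have $\omega=dd^c\Phi$. Here $\Phi$ is $K$-invariant and equals $-\sum\log(1-|z_i|^2)$ on the maximal polydisc. In particular
\[
0\leq\Phi(z)\leq r\,d(o,z).
\]

A function $\psi$ is \emph{$\omega$-psh} if $\psi+\Phi$ is plurisubharmonic; we allow $\psi\equiv-\infty$. Lelong numbers are normalized so that $\log|z|^2$ has Lelong number $1$. Let $\PP_m$ be the set of $\Gamma$-invariant $\omega$-psh functions $\psi\leq0$ with Lelong number $\geq m$ at every point of $\Vt$.

\begin{lemma}\label{schwarz}
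Let $\psi\leq0$ be $\omega$-psh, and let $a>0$ and $R\geq1$. Suppose that $\psi$ has Lelong number $\geq a$ at $x$, or that $\psi\leq-a$ on $B(x,1)$. Then
\[
\psi(y)\leq r(R+1)-ae^{-R}\qquad\text{for } d(x,y)\leq R.
\]
\end{lemma}

\begin{proof}
We may assume $x=o$. Put $t_s=\tanh(s/2)$, so that $\log(t_{R+1}/t_R)\geq e^{-R}$ and $\log(1/t_1)\leq1$. On the complex line through $y$, the function $u=\psi+\Phi$ is subharmonic, and $u\leq r(R+1)$ on the disc of radius $t_{R+1}$. In the first case the Schwarz lemma gives
\begin{equation}\label{eq:lelong}
\psi(y)\leq u(y)\leq r(R+1)+2a\log(\|y\|/t_{R+1}).
\end{equation}
In the second case $u\leq r(R+1)-a$ on the disc of radius $t_1$, and we apply the three circles theorem.
\end{proof}

The uniform bound \eqref{eq:lelong} shows that lower bounds for Lelong numbers pass to regularized suprema and upper limits of families that are locally bounded above.

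We also use three standard facts.

(a) Let $\Gamma<G$ be discrete, and let $B_k=\sum|s_i|^2$ for an orthonormal basis $(s_i)$ of $H_k$. The Poincar\'e series for the Bergman kernel shows that $B_k=O(k^n)$ locally uniformly, and that $n!k^{-n}B_k\to1$ at points with trivial stabilizer. If $\Gamma$ is a lattice, the convergence holds in $L^1(X)$, by \eqref{eq:dim} and Scheff\'e's lemma.

(b) (H\"ormander--Demailly \cite{De1}.) Let $\sigma$ be a possibly singular weight on $\D$ or $X$ with $(k-p)\omega+dd^c\sigma\geq\lambda\omega$, where $\lambda>0$. If $v$ is a $\dbar$-closed $\LL^k$-valued $(0,1)$-form of finite weighted norm, then the minimal solution of $\dbar u=v$ satisfies
\[
\int|u|^2e^{-\sigma}\leq\frac{C}{\lambda}\int|v|^2e^{-\sigma}.
\]
If $\Gamma$ has torsion, apply this on the complete K\"ahler manifold given by a torsion-free normal subgroup of finite index. The minimal solution is $\Gamma$-invariant by uniqueness.

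(c) (Uniform Skoda integrability \cite{Ze}.) The $\omega$-psh functions $\varphi\leq0$ with $\sup_{B(o,1)}\varphi>-1$ form a relatively compact subset of $L^1_{\rm loc}$. Hence there are $\alpha\in(0,1]$ and $C$ such that $\int_{B(o,1)}e^{-\alpha\varphi}\leq C$ for all of them.

\subsection{The lower bound for $F$}

The next lemma holds for every discrete $\Gamma<G$, with the same definition of $F$.

\begin{lemma}\label{lower}
For each $m$ there is $\psi_m\in\PP_m$ such that the subset $\{\psi_m<0\}$ of $X$ has measure at most $F(m)$.
\end{lemma}

\begin{proof}
Let $P_k\leq B_k$ be the Bergman function of the subspace $S_k(m)$. Let $\psi_m$ be the upper semicontinuous regularization of $\limsup_k k^{-1}\log P_k$. By (a) and \eqref{eq:lelong}, $\psi_m\in\PP_m$. Where $\psi_m<0$ we have $P_k\to0$, so $n!k^{-n}(B_k-P_k)\to1$ almost everywhere on this set. Since $\int_X(B_k-P_k)=\dim H_k/S_k(m)$, the claim follows from Fatou's lemma.
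\end{proof}

\subsection{The upper bound for $F$}

Let $M\geq1$ be a constant to be chosen. Let $\varphi\in\PP_M$ be the regularized supremum of $\PP_M$, and put
\[
E=\{x\in\D\mid\varphi\leq-1\text{ on }B(x,1)\},\qquad A=\Gamma\backslash N_3(E).
\]
The set $E$ is closed and $\Gamma$-invariant. Outside $E$ the function $\varphi$ is bounded on average, but it may still have poles. We remove them by a variant of Demailly's regularization \cite{De2}.

For an invariant set $E$ and $s\in\{1,2\}$, convolution with a fixed radial bump function gives an invariant smooth function $0\leq\chi_s\leq1$. It equals $1$ on $N_s(E)$, vanishes outside $N_{s+1}(E)$, and has uniformly bounded first and second derivatives.

\begin{lemma}\label{weight}
One can choose $M$, depending only on $\D$, so that the following holds. We have $\Vt\subset E$, and if $E\neq\D$, there is a $\Gamma$-invariant function $\sigma$ on $\D$, bounded above, such that
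\begin{enumerate}
\item $dd^c\sigma\geq-\omega/2$;
\item $\sigma=0$ outside $N_2(E)$;
\item $\sigma$ has Lelong number $\geq2$ at every point of $\Vt$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $E\neq\D$. Take $\alpha$ from (c). For a multiple $k_0$ of $p$, put
\[
\beta(x)=\sup\Bigl\{|s(x)|^2\Bigm| s\in H^0(\D,\LL^{k_0}),\ \int_{\D}|s|^2e^{-\alpha\varphi}\leq1\Bigr\}.
\]
This function is $\Gamma$-invariant, and $k_0^{-1}\log\beta$ is $\omega$-psh. Since $\varphi\leq0$, the mean value inequality gives $\beta\leq C_1$. Each $s$ in the definition vanishes to order $\geq\alpha M-n$ on $\Vt$. By \eqref{eq:lelong}, $\log\beta$ has Lelong number $\geq\alpha M-n$ there.

We claim that $\beta\geq C_2^{-1}$ outside $E$ if $k_0$ is a large constant. Move a point $x\notin E$ to $o$. Let $\theta$ be a fixed cutoff function supported in $B(o,1)$ and equal to $1$ near $o$. Let $e$ be the standard frame of $\LL^{k_0}$, with $|e(o)|=1$. The weight $\alpha\varphi+n\theta\log|z|^2$ has $dd^c\geq-C\omega$. For $k_0$ large, (b) gives a solution of $\dbar u=e\,\dbar\theta$ whose weighted norm is bounded, by (c). The logarithmic pole forces $u(o)=0$. Thus $s=\theta e-u$ is holomorphic, $|s(o)|=1$, and $\int|s|^2e^{-\alpha\varphi}\leq C_2$. This proves the claim. The constants $k_0,C_1,C_2$ do not depend on $M$, and we may assume $C_1C_2>1$.

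For $N>0$ put $\psi=N^{-1}\log(\beta/C_1)$ and $\eta=N^{-1}\log(C_1C_2)$. Then $\psi\leq0$ everywhere, and $\psi\geq-\eta$ outside $E$. Fix $N$ so large that $dd^c(\psi+2\eta\chi_1)\geq-\omega/2$. Then fix $M$ with $\alpha M-n\geq2N$. Since $\beta=0$ on $\Vt$, we have $\Vt\subset E$. Define
\[
\sigma=\begin{cases}
\psi+2\eta&\text{on }N_1(E),\\
\max(\psi+2\eta\chi_1,\,0)&\text{on }\D\setminus E.
\end{cases}
\]
The two formulas agree on the overlap, where $\chi_1=1$ and $\psi+2\eta>0$. Properties (1)--(3) follow.
\end{proof}

\begin{lemma}\label{upper}
We have $F(1)\leq2|A|$.
\end{lemma}

\begin{proof}
If $E=\D$, this follows from \eqref{eq:dim}. Otherwise let $f\in H_k$, and let $u$ be the minimal solution of $\dbar u=-f\,\dbar\chi_2$ on $X$ for the weight $k\sigma$. Since $\sigma=0$ where $\dbar\chi_2\neq0$, (b) gives for large $k$
\begin{equation}\label{eq:hormander}
\int_X|u|^2e^{-k\sigma}\leq\frac{C}{k}\int_X|f|^2.
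\end{equation}
The section $s=(1-\chi_2)f-u$ is holomorphic, and it lies in $H_k$ because $\sigma$ is bounded above. Near $\Vt$ it equals $-u$, so it vanishes to order $\geq2k-n\geq k$ on $\Vt$. Thus $f\mapsto s$ is a linear map $H_k\to S_k(1)$.

If $f$ lies in the kernel $W$ of this map, then $f=u$ outside $A$, where $\sigma=0$. By \eqref{eq:hormander}, $\int_A|f|^2\geq\frac12\int_X|f|^2$ for large $k$. Summing over an orthonormal basis of $W$, we obtain
\[
\dim H_k/S_k(1)\leq\dim W\leq2\int_AB_k.
\]
Now apply (a).
\end{proof}

\subsection{Proof of Proposition \ref{localize}}

The set $A$ is open, and it is nonempty because $\Vt\subset E$. Lemma \ref{upper} gives the first inequality.

Let $m\geq M$, and take $\psi_m$ from Lemma \ref{lower}. Then $(M/m)\psi_m\in\PP_M$, so $\psi_m\leq(m/M)\varphi$. Hence $\psi_m\leq-m/M$ on $B(x,1)$ for all $x\in E$. By Lemma \ref{schwarz},
\[
\psi_m\leq r(R+4)-(m/M)e^{-R-3}\qquad\text{on }N_{R+3}(E).
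\]
The right side is negative when $m\geq6e^3rM\cdot Re^R$. In that case $N_R(A)\subset\{\psi_m<0\}$, and Lemma \ref{lower} gives $|N_R(A)|\leq F(m)$.

\section{Proof of Proposition \ref{expand}}\label{sec:expand}

We run a random walk from $A$ and pass to a stationary limit. Slow growth of the neighbourhoods of $A$ will make the entropy of the limit smaller than that of every flag variety. This contradicts the structure theorem of Nevo--Zimmer. Applying that theorem to limits of Ces\`aro averages goes back to Fr\k{a}czyk--Gelander \cite{FG}. A log-Lipschitz smoothing, and property (T) applied to the square root of a density, are also used in \cite{GMSY}.

\subsection{Entropy of flag varieties}

Put $G_t=\{g\in G\mid d(o,go)<t\}$. Let $\mu$ be a symmetric, bi-$K$-invariant, absolutely continuous probability measure on $G$ whose compact support has nonempty interior. For a $\mu$-stationary $G$-space $(Z,\nu)$, the Furstenberg entropy is
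\[
h_\mu(Z,\nu)=\int_G\operatorname{KL}(g\nu\,\|\,\nu)\,d\mu(g),
\]
where $\operatorname{KL}$ is relative entropy. It does not increase under factor maps. On a flag variety $G/Q$, the only stationary measure is the $K$-invariant one $\nu_Q$.

\begin{theorem}[Nevo--Zimmer {\cite[Theorem 1]{NZ}}]\label{NZ}
Let $G$ be a connected simple Lie group with finite centre and real rank $\geq2$. If an ergodic $\mu$-stationary space $(Z,\nu)$ is not measure preserving, then it has a factor $(G/Q,\nu_Q)$ with $Q$ a proper parabolic subgroup.
\end{theorem}

\begin{lemma}\label{flag}
There are $\ell>1$ and a measure $\mu$ as above, concentrated on $G_\ell$, such that $h_\mu(G/Q,\nu_Q)>(p-1-\varepsilon)\ell$ for all proper parabolic subgroups $Q$.
\end{lemma}

\begin{proof}
In suitable coordinates $H=(t_1,\dots,t_r)$ on a maximal split Cartan subspace, the positive restricted roots are
\[
t_i,\qquad (t_i\pm t_j)/2\ \ (i<j),\qquad t_i/2,
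\]
with multiplicities $1$, $a$ and $2b$ respectively. Moreover $p=2+a(r-1)+b$ and $d(o,e^Ho)=\max|t_i|$; see \cite{Sa}. Let $\mu$ be normalized Haar measure on
\[
K\exp\{H\mid\ell-1<t_r<\dots<t_1<\ell\}K.
\]
It is symmetric because $-1$ belongs to the Weyl group.

We may assume that $Q$ is standard and maximal. Its nilradical $\mathfrak n$ then contains the root spaces of $t_1$, $(t_1+t_j)/2$ for $j>1$, and $t_1/2$. So for $H$ in the above range, the sum $2\rho_Q$ of the roots in $\mathfrak n$ satisfies
\[
2\rho_Q(H)\geq(1+a(r-1)+b)(\ell-1)=(p-1)(\ell-1).
\]

Let $w$ be a unit vector spanning $\bigwedge^{\dim\mathfrak n}\mathfrak n\subset\bigwedge\mathfrak g$, for the inner product given by the Cartan involution. The Jacobian of $g$ at $kQ$ is $|gkw|^{-1}$. Hence
\[
\operatorname{KL}(g\nu_Q\,\|\,\nu_Q)=\int_K\log|gkw|\,dk,
\]
which is bi-$K$-invariant in $g$. Since $e^H$ is self-adjoint, $|e^Hkw|\geq e^{2\rho_Q(H)}|\langle kw,w\rangle|$. The function $\langle kw,w\rangle$ is real analytic and nonzero on the connected group $K$, so the logarithm of its absolute value is integrable. Thus $h_\mu(G/Q,\nu_Q)\geq(p-1)(\ell-1)-C$ with $C$ independent of $\ell$. Now take $\ell$ large.
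\end{proof}

\subsection{The random walk}

Fix $\ell$ and $\mu$ as in Lemma \ref{flag}. Suppose that Proposition \ref{expand} fails. Then there is a sequence of triples $(\Gamma,A,R)$ with $R\to\infty$ and
\begin{equation}\label{eq:false}
|N_R(A)|<e^{(p-1-\varepsilon)R}|A|,\qquad|N_R(A)|<R^{-2}|X|.
\end{equation}
We suppress the index of the sequence. We regard sets and functions on $X$ as right $K$-invariant ones on $Y=\Gamma\backslash G$, and normalize Haar measure compatibly.

Choose a finite set $\Sigma\subset G$ with $G_2\subset G_1\Sigma$. Since $d$ is a length metric, $G_{t+1}\subset G_1\Sigma^t$ for integers $t\geq0$. Hence
\begin{equation}\label{eq:cover}
|N_{t+1}(S)|\leq(\#\Sigma)^t|N_1(S)|\qquad\text{for all }S\subset X.
\end{equation}
Let $\kappa(g)$ be the probability density proportional to $e^{-\Lambda d(o,go)}$. Here $\Lambda$ is a constant so large that $\int_{G\setminus G_t}\kappa=O((4\#\Sigma)^{-t})$. Define
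\[
Pf(y)=\int f(yg)\,d\mu(g),\qquad Uf(y)=\int f(yg)\kappa(g)\,dg.
\]
These operators commute on functions on $X$, because $(G,K)$ is a Gelfand pair. If $f$ is a probability density on $X$, then $\log Uf$ is $\Lambda$-Lipschitz. If moreover $f$ is concentrated on $S$, then
\begin{equation}\label{eq:sqrt}
\int\sqrt{Uf}\leq C|N_1(S)|^{1/2}.
\end{equation}
This follows from \eqref{eq:cover} and the Cauchy--Schwarz inequality on $N_1(S)$ and on each shell $N_{t+1}(S)\setminus N_t(S)$.

Put
\[
T=\lfloor(R-1)/\ell\rfloor,\qquad f_j=UP^j(1_A/|A|),\qquad u=\frac1T\sum_{j<T}f_j.
\]
Then $Pf_j=f_{j+1}$, the function $\log u$ is $\Lambda$-Lipschitz, and $\|Pu-u\|_1\leq2/T$. By \eqref{eq:sqrt}, $\int\sqrt{f_j}\leq C|N_R(A)|^{1/2}$ for $j\leq T$. With \eqref{eq:false}, this gives
\begin{equation}\label{eq:sparse}
|X|^{-1/2}\int\sqrt u\leq C\sqrt T/R\longrightarrow0.
\end{equation}

Write $\Ent(f)=-\int f\log f$. We have $\Ent(f_0)\geq\log|A|$, since $f_0\leq1/|A|$. By Jensen's inequality,
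\[
\Ent(f_T)\leq2\log\int\sqrt{f_T}\leq\log|N_R(A)|+C.
\]
The increment
\[
J(f)=\Ent(Pf)-\Ent(f)=\iint f(yg)\log\frac{f(yg)}{Pf(y)}\,d\mu(g)\,dy
\]
is a convex function of $f$, because $(s,t)\mapsto s\log(s/t)$ is convex. Therefore \eqref{eq:false} gives
\begin{equation}\label{eq:entropy}
J(u)\leq\frac{\Ent(f_T)-\Ent(f_0)}{T}\leq(p-1-\varepsilon)\ell+o(1).
\end{equation}

\subsection{The stationary limit}

Let $\HH$ be the space of positive functions $v$ on $\D$ such that $v(o)=1$ and $\log v$ is $\Lambda$-Lipschitz. It is compact and metrizable for locally uniform convergence. The group $G$ acts continuously by
\[
(g\cdot v)(z)=v(g^{-1}z)/v(g^{-1}o),
\]
and it fixes the constant function $\mathbf1$. For $y\in Y$ put $v_y(z)=u(yz)/u(yo)$, so that $v_{yg}=g^{-1}\cdot v_y$. Let $\nu_u$ be the image of the probability measure $u\,dy$ under $y\mapsto v_y$. Right invariance of $dy$ gives
\begin{equation}\label{eq:RN}
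d(g\nu_u)(v)=v(go)\,d\nu_u(v)\qquad(g\in G).
\end{equation}
Define continuous functions on $\HH$ by
\[
\bar v=\int v(go)\,d\mu(g),\qquad\Psi(v)=\int v(go)\log\frac{v(go)}{\bar v}\,d\mu(g).
\]
Then $\int|\bar v-1|\,d\nu_u=\|Pu-u\|_1$ and $\int\Psi\,d\nu_u=J(u)$.

Along a subsequence, $\nu_u$ converges weakly to a probability measure $\nu$. The limit satisfies \eqref{eq:RN} and is concentrated on $\{\bar v=1\}$. By \eqref{eq:entropy},
\begin{equation}\label{eq:limit}
\int\Psi\,d\nu\leq(p-1-\varepsilon)\ell.
\end{equation}

\begin{lemma}\label{noatom}
We have $\nu(\{\mathbf1\})=0$.
\end{lemma}

\begin{proof}
By property (T) there are a compact set $\Omega\subset G$ and $\delta>0$, independent of $\Gamma$, such that
\[
\max_{g\in\Omega}\|\xi(\cdot\,g)-\xi\|^2\geq\delta\|\xi-\xi_0\|^2\qquad(\xi\in L^2(Y)).
\]
Here $\xi_0$ is the projection to the constants, which is zero if $|X|=\infty$.

Let $W$ be a neighbourhood of $\mathbf1$ in $\HH$. Choose a continuous function $0\leq\zeta\leq1$ on $\HH$ with $\zeta(\mathbf1)=1$, whose support is contained in $W$ together with all its translates by $\Omega$. Take $\xi(y)=\zeta(v_y)\sqrt{u(y)}$. Then $\|\xi_0\|\to0$ by \eqref{eq:sparse}, and $\|\xi\|^2\to\int\zeta^2d\nu\geq\nu(\{\mathbf1\})$. On the other hand,
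\[
\|\xi(\cdot\,g)-\xi\|^2=\int\bigl|\zeta(g^{-1}\cdot v)\sqrt{v(go)}-\zeta(v)\bigr|^2d\nu_u(v).
\]
The integrand is continuous on $\Omega\times\HH$, so these integrals converge uniformly in $g\in\Omega$. It is bounded independently of $W$, and it vanishes at $v=\mathbf1$ and outside $W$. Hence $\delta\,\nu(\{\mathbf1\})\leq C\,\nu(W\setminus\{\mathbf1\})$. Now let $W$ shrink to $\mathbf1$.
\end{proof}

We can now finish the proof. The probability measures on $\HH$ that satisfy \eqref{eq:RN} and are concentrated on $\{\bar v=1\}$ form a compact convex set. Each such measure $\nu'$ is $\mu$-stationary, and $h_\mu(\HH,\nu')=\int\Psi\,d\nu'$. The extreme points are ergodic, since both conditions are preserved by restriction to an invariant subset. By \eqref{eq:RN}, the only $G$-invariant member is the Dirac measure at $\mathbf1$.

By Choquet's theorem and Lemma \ref{noatom}, $\nu$ is an average of ergodic stationary measures that are not invariant. By Theorem \ref{NZ} and Lemma \ref{flag}, each of them has entropy greater than $(p-1-\varepsilon)\ell$. This contradicts \eqref{eq:limit} and proves Proposition \ref{expand}. The proof of Theorems \ref{main} and \ref{general} is complete.

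\section{Applications}\label{sec:appl}

\subsection{Proof of Corollary \ref{birational}}

Let $\widetilde X\to\FL^*$ be a resolution. We use \cite[Theorems 1.3 and 1.4]{Ma1} with $a=1/2$, together with the reduction to quasi-cyclic lattices in \cite[\S1.2]{Ma1}; see also \cite{Ma2}. These show that, for fixed $n\geq15$, the divisor $K_{\widetilde X}-\LL/2$ is big for all but finitely many $L$.

Let $V$ be a very general member of a covering family of $d$-dimensional subvarieties. Cut down the base so that the total space is generically finite over $\widetilde X$, and resolve. The ramification formula and adjunction show that $K_V-\LL/2$ is $\mathbb{Q}$-effective on a smooth model of $V$. Thus $\vol(K_V)\geq2^{-d}\deg V$, and the lower bound follows from Theorem \ref{main}.

For the upper bound we use a fixed ambient variety, as in \cite{ABL}. All even lattices of signature $(2,n)$ embed primitively in one even unimodular lattice of signature $(2,n')$, where $n'$ depends only on $n$ \cite{Ni}. Elements of the stable orthogonal group extend to it. Hence $\LL$ is pulled back from a fixed Baily--Borel compactification, and $k_1\LL$ is base point free on $\FL^*$ for some $k_1$ depending only on $n$.

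A general complete intersection $V^*$ of $c=n-d$ members of $|k_1\LL|$ is irreducible and normal, of degree $k_1^c\vol(\FL)$. On $\FL^*$ we have $K+B/2\sim_{\mathbb{Q}}n\LL$ with $B$ the effective branch divisor \cite{GHS1}. Adjunction on the smooth locus gives
\[
\vol(K_V)\leq(n+ck_1)^d\,k_1^c\,\vol(\FL).
\]
These subvarieties cover $\FL$, which proves the upper bound.

For $K3$ surfaces of genus $g>2$, the volume is a constant multiple of
\[
(g-1)^{10}\prod_{q\mid g-1}(1+q^{-10}),
\]
the product being over primes \cite[\S3]{GHS2}. It therefore has order $g^{10}$. Finally, a surface of general type satisfies $\vol(K_V)/9-1\leq p_g\leq\vol(K_V)/2+2$, by the Bogomolov--Miyaoka--Yau and Noether inequalities.

\subsection{Proof of Theorem \ref{lefschetz}}

Let $N$ be the normal bundle and $c$ its rank. After passing to a cover of degree at most $2$, we may assume $\Gamma<G$. Let $\Gamma_V$ be the image of $\pi_1(V)$, and suppose that it has infinite index. Then $V$ lifts to $X'=\Gamma_V\backslash\D$, which has infinite volume. We define $H_k$, $S_k(m)$ and $F$ on $X'$, using the image of this lift.

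The graded pieces of the filtration of $H_k$ by order of vanishing along $V$ embed in $H^0(V,\LL^k\otimes\Sym^jN^\vee)$. Fix a point of $V$ and a very ample divisor. Since $N$ is nef, $\Sym^jN^\vee$ has no line subbundle of positive degree on any smooth curve. Restricting to general complete intersection curves through the fixed point, we see that a nonzero section vanishes there to order at most $C_Vk$, with $C_V$ independent of $j$. Therefore
\[
h^0(V,\LL^k\otimes\Sym^jN^\vee)\leq\binom{j+c-1}{c-1}\binom{C_Vk+n-c}{n-c}
\]
for an integer $C_V$. Summing over $j<km$ gives $F(m)=O(m^c)$.

Let $A\subset X'$ be the $1$-neighbourhood of the image of $V$. By Lemma \ref{schwarz}, the function $\psi_m$ of Lemma \ref{lower} is negative on $N_R(A)$ when $m>r(R+2)e^{R+1}$. Hence
\[
|N_R(A)|=O\bigl((Re^R)^{p-2}\bigr)\qquad(R\to\infty).
\]
Since $|X'|=\infty$, Proposition \ref{expand} gives $|N_R(A)|\geq e^{(p-3/2)R}|A|$ for large $R$. This is a contradiction.

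\begin{thebibliography}{99}

\bibitem{Ab} Abramovich, D. \textit{A linear lower bound on the gonality of modular curves.} Internat. Math. Res. Notices (1996), no. 20, 1005--1011.

\bibitem{ABL} Agostini, D.; Barros, I.; Lai, K.-W. \textit{On the irrationality of moduli spaces of K3 surfaces.} arXiv:2011.11025.

\bibitem{BS} Bader, U.; Sauer, R. \textit{Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group.} Preprint, 2024.

\bibitem{Be} Berman, R. \textit{Bergman kernels and equilibrium measures for line bundles over projective manifolds.} Amer. J. Math. \textbf{131} (2009), 1485--1524.

\bibitem{Br} Brunebarbe, Y. \textit{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures.} arXiv:2007.12965.

\bibitem{De1} Demailly, J.-P. \textit{Estimations $L^2$ pour l'op\'erateur $\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete.} Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

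\bibitem{De2} Demailly, J.-P. \textit{Regularization of closed positive currents and intersection theory.} J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem{EKL} Ein, L.; K\"uchle, O.; Lazarsfeld, R. \textit{Local positivity of ample line bundles.} J. Differential Geom. \textbf{42} (1995), 193--219.

\bibitem{FG} Fr\k{a}czyk, M.; Gelander, T. \textit{Infinite volume and infinite injectivity radius.} Ann. of Math. \textbf{197} (2023), 389--421.

\bibitem{FL} Fr\k{a}czyk, M.; Lowe, B. \textit{Minimal submanifolds and waists of locally symmetric spaces.} arXiv:2412.01510 and arXiv:2609.40200.

\bibitem{GMSY} Gekhtman, I.; Machado, S.; Solan, O.; Yifrach, Y. \textit{Applications of almost stationarity I: quantitative growth of injectivity radius and the Stuck--Zimmer theorem.} arXiv:2608.01382.

\bibitem{GHS1} Gritsenko, V.; Hulek, K.; Sankaran, G. K. \textit{The Kodaira dimension of the moduli of K3 surfaces.} Invent. Math. \textbf{169} (2007), 519--567.

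\bibitem{GHS2} Gritsenko, V.; Hulek, K.; Sankaran, G. K. \textit{The Hirzebruch--Mumford volume for the orthogonal group and applications.} Doc. Math. \textbf{12} (2007), 215--241.

\bibitem{HT} Hwang, J.-M.; To, W.-K. \textit{Uniform boundedness of level structures on abelian varieties over complex function fields.} Math. Ann. \textbf{335} (2006), 363--377.

\bibitem{Ma1} Ma, S. \textit{Finiteness of stable orthogonal modular varieties of non-general type.} arXiv preprint, 2013.

\bibitem{Ma2} Ma, S. \textit{On the Kodaira dimension of orthogonal modular varieties.} Invent. Math. \textbf{212} (2018), 859--911.

\bibitem{Mu} Mumford, D. \textit{Hirzebruch's proportionality theorem in the non-compact case.} Invent. Math. \textbf{42} (1977), 239--272.

\bibitem{Na} Nakamaye, M. \textit{Seshadri constants at very general points.} Trans. Amer. Math. Soc. \textbf{357} (2005), 3285--3297.

\bibitem{NR} Napier, T.; Ramachandran, M. \textit{The $L^2$ $\dbar$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds.} J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

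\bibitem{NZ} Nevo, A.; Zimmer, R. J. \textit{A structure theorem for actions of semisimple Lie groups.} Ann. of Math. \textbf{156} (2002), 565--594.

\bibitem{Ni} Nikulin, V. V. \textit{Integral symmetric bilinear forms and some of their applications.} Math. USSR Izv. \textbf{14} (1980), 103--167.

\bibitem{No} Nori, M. V. \textit{Zariski's conjecture and related problems.} Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 305--344.

\bibitem{Sa} Satake, I. \textit{Algebraic structures of symmetric domains.} Iwanami Shoten and Princeton University Press, 1980.

\bibitem{Ze} Zeriahi, A. \textit{Volume and capacity of sublevel sets of a Lelong class of plurisubharmonic functions.} Indiana Univ. Math. J. \textbf{50} (2001), 671--703.

\end{thebibliography}
\end{document}
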